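\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{note}[thm]{Note}
\newtheorem{question}[thm]{Question}

\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\seq}[1]{\langle #1\rangle}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\LT}{\mathsf{LT}}
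\newcommand{\WUF}{\mathsf{WUF}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Lim}{\operatorname{Lim}}

\title{Ultrafilters and \L o\'s's Theorem in $L(\R)[U]$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Axiom of Choice, \L o\'s's theorem, Rudin--Keisler order, Selective ultrafilter, Solovay model}
\subjclass[2020]{Primary 03E25, 03E35, 03E05, 03C20}

\begin{document}

\begin{abstract}
We study the model $L(\R)[U]$ obtained by adding a generic selective
ultrafilter $U$ to the Solovay model.
We prove that every ultrafilter over $\om$ in this model is isomorphic to an
iterated sum of $U$.
Hence it is consistent with $\ZF+\DC$ that non-principal ultrafilters over $\om$
exist, are linearly ordered by the Rudin--Keisler order, and form a surjective
image of the reals.
When the ground model is $L$, the same classification holds for ultrafilters
over any set of sets of ordinals, and all of them satisfy \L o\'s's theorem.
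The proof uses Fourier analysis on powers of the group $A_5$.
\end{abstract}
\maketitle

\section{Introduction}
To use ultrapowers one needs a supply of ultrafilters, and one needs
\L o\'s's theorem ($\LT$). Without the Axiom of Choice these two requirements
compete. Howard \cite{H} showed that $\LT$ implies $\AC$ if every filter
extends to an ultrafilter, while in Blass's model \cite{B1} $\LT$ holds because
all ultrafilters are principal.
Usuba \cite{U} asked how much of $\AC$ follows from $\LT$ together with $\WUF$, the
statement that every infinite set carries a non-principal ultrafilter. He proved that
choice for $\om_1$ many pairs does not follow.

Usuba's model has the same reals as its ground model of $\ZFC$, and it contains all
the ultrafilters over $\om$ of that model. So it leaves open what the existence of one
ultrafilter implies about the others. In $\ZFC$ there are
$2^{2^{\om}}$ ultrafilters over $\om$ (Posp\'i\v{s}il \cite{P}), and some of them are
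incomparable in the Rudin--Keisler order (Kunen \cite{K2}). The evident way to get
new ultrafilters from a given $U$ without choice gives far fewer.

\begin{define}
Let $U$ be an ultrafilter over $\om$, and $D_n$ an ultrafilter over $S_n$ for $n<\om$.
The \emph{sum} $\sum_U D_n$ consists of the sets $X\subseteq\bigcup_n(\{n\}\times S_n)$ with
\[
\{n\mid \{s\mid \seq{n,s}\in X\}\in D_n\}\in U.
\]
The \emph{iterated sums of $U$} form the least class which contains the ultrafilter over a
one-point set and is closed under $\sum_U$.
\end{define}

The standard model of set theory with a single given ultrafilter is $L(\R)[U]$, where
$L(\R)$ is the Solovay model \cite{So} and $U$ is generic for
$\seq{[\om]^\om,\subseteq^*}$. It satisfies the Dependent Choice $\DC$, and hence $\WUF$.

\begin{question}\label{q}
Does $L(\R)[U]$ have any ultrafilter over $\om$ other than copies of the iterated sums of $U$?
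\end{question}

As far as we know, this question goes back to Blass's study of selective ultrafilters in
the L\'evy model \cite{B2}. Several restrictions on $L(\R)[U]$ are known. It has no new
sets of ordinals (Henle--Mathias--Woodin \cite{HMW}), and it keeps the perfect set property
(Di Prisco--Todorcevic \cite{DT}). Larson--Zapletal \cite{LZ} developed a general theory
of such extensions, which limits the kinds of ultrafilters they contain.
The closest classification result is due to Raghavan--Todorcevic \cite{RT}: in $\ZFC$,
an ultrafilter over $\om$ which is Tukey reducible to a selective $U$ is isomorphic to an
iterated sum of $U$. There the reduction is given, and it can be taken to be continuous.
In Question \ref{q} the ultrafilter may have an arbitrary definition from $U$.

In Section \ref{sec5} we answer the question.

\begin{thm}\label{main}
In $L(\R)[U]$, every ultrafilter over $\om$ is isomorphic to an iterated sum of $U$.
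\end{thm}

This is an analogue for $\om$ of Kunen's theorem \cite{K1} that, in the canonical inner model
for a measurable cardinal, every measure is isomorphic to a finite power of the normal one.
It shows that the theorems of Posp\'i\v{s}il and Kunen quoted above do not follow from
$\ZF+\DC+\WUF$.

\begin{cor}\label{cor}
The following hold in $L(\R)[U]$:
\begin{enumerate}
\item The Rudin--Keisler order on the ultrafilters over $\om$ is linear, and
$U$ is below every non-principal one.
\item Every non-principal P-point is isomorphic to $U$.
\item The set $\beta\om$ of all ultrafilters over $\om$ is a surjective image of $\R$.
In particular $\p(\R)$ does not inject into $\beta\om$.
\end{enumerate}
\end{cor}

Under large cardinals we get a theorem of $\ZFC$ about definability from an
arbitrary selective ultrafilter.

\begin{thm}[In $\ZFC$]\label{zfc}
Suppose there is a supercompact cardinal, and let $U$ be a selective ultrafilter over $\om$.
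Then an ultrafilter over $\om$ belongs to $L(\R)[U]$ if and only if it is isomorphic
to an iterated sum of $U$.
\end{thm}

In Section \ref{sec6} we turn to larger index sets and to \L o\'s's theorem.

\begin{thm}\label{large}
Suppose the Solovay model is built over $L$. In $L(\R)[U]$, let $D$ be an ultrafilter over a set of
sets of ordinals. Then $D$ is isomorphic to an iterated sum of $U$, and
\L o\'s's theorem holds for all ultraproducts by $D$.
\end{thm}

This covers ultrafilters over ordinals and over sets of reals. So Usuba's
\L o\'s Property, which concerns ultrafilters over ordinals (see \cite{DGK}), holds in this model.
Moreover, of any two ultrapowers of a structure by such ultrafilters, one embeds elementarily
into the other. We do not know whether $\LT$ holds there for all index sets
(Question \ref{open}).

The usual way to show that a symmetric extension has few ultrafilters, as in \cite{B1} and \cite{U},
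is to flip a generic set on a measure one set. Here a flip does not preserve the
generic ultrafilter, and we use triples instead. Let $D$ be defined from $U$ over an intermediate
model $M$. Given $\gamma:\om\to A_5$, we write $\gamma=x_1x_2x_3$ with each $x_l$ random over $M$.
The main step, in Section \ref{sec4}, extends $U\cap M$ to an ultrafilter in every random extension
$M[x]$, in such a way that for every $\gamma$ the three extensions are compatible with each other and with $U$.
Then the $D$-limit of $\gamma$ is the product of three values of one measurable function,
and this determines $D$.

The estimate on $A_5$ in Section \ref{sec3} is a form of Gowers's argument for
quasirandom groups \cite{G}. Its use for detecting single coordinates comes from
the analysis of linear equations over non-abelian groups \cite{EHR,BK}.
Homomorphisms on $\p(\om)$ were studied through approximate homomorphisms by Farah \cite{F2}.
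Lemma \ref{balance} is the known fact that ultrafilters are balanced virtual conditions in the
sense of \cite{LZ}.

\section{Preliminaries}\label{sec2}
Let $V$ be a model of $\ZFC$ with an inaccessible cardinal $\ka$, and let $G$ be
$(V,\Col(\om,{<}\ka))$-generic. Let $W$ be $L(\R)$ as computed in $V[G]$.
Let $\bbP=\seq{[\om]^\om,\subseteq^*}$, and let $U$ be $(V[G],\bbP)$-generic.
{\bf We work in $V[G][U]$ unless we say otherwise.}
This is a model of $\ZFC$ with the same reals as $W$.
Every condition lies in some such $U$, so what we prove about $W[U]$ is forced over $W$.

Since $\bbP$ is $\sigma$-closed, $W[U]$ satisfies $\ZF+\DC$.
The ultrafilter $U$ is \emph{selective}: given $X_n\in U$ for $n<\om$,
there is $H\in U$ such that $m\in X_n$ whenever $n<m$ are in $H$.
An infinite set $a\subseteq\om$ \emph{diagonalizes} a family if $a\subseteq^*X$ for every member $X$.
Every countable subfamily of $U$ is diagonalized by an element of $U$.

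Elements of an ultrafilter are called \emph{measure one sets}. Two ultrafilters are
\emph{isomorphic} if a bijection between measure one sets carries one to the other.
We put $f_*(D)=\{X\mid f^{-1}(X)\in D\}$, and $D'$ is \emph{Rudin--Keisler below} $D$ if
$D'=f_*(D)$ for some $f$. For a function $\gamma$ into a compact metric space, for instance a finite set,
$\lim_D\gamma$ is its limit along $D$.

\begin{define}
The \emph{terms} over a set $S$ are generated as follows. Each $s\in S$ is a term, and
each $\om$-sequence of terms is a term. The two kinds are kept formally distinct.
For a term $t$ we define an ultrafilter $U_t$ over $S$. If $t=s\in S$, it is the principal ultrafilter at $s$.
If $t=\seq{t_n\mid n<\om}$, then
\[
U_t=\{X\subseteq S\mid \{n\mid X\in U_{t_n}\}\in U\}.
\]
\end{define}
The set of elements of $S$ which occur in $t$ belongs to $U_t$, and it is countable in any inner model of
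$\ZFC$ containing $t$. If $S$ is a countable ordinal, then terms over $S$ are coded by reals
and each $U_t$ is in $W[U]$.

A \emph{small model} is a model $V[H]$, where $H\in V[G]$ is $V$-generic for a poset of size $<\ka$.

\begin{fact}[Solovay \cite{So}]\label{solovay}
Every element of $W$ is definable in $V[G]$ from a real and ordinals.
For a small model $M$ the following hold:
\begin{enumerate}
\item Every set of size $<\ka$ in $M$ is countable in $V[G]$. Every real lies in an extension
of $M$ by a poset of size $<\ka$, and such an extension inside $V[G]$ is again small.
\item $V[G]$ is a $\Col(\om,{<}\ka)$-extension of $M$. By homogeneity, the truth in $V[G]$
of a formula with parameters from $M$ is definable in $M$.
\item Every set of reals definable in $V[G]$ with parameters from $M$ is Lebesgue measurable.
\end{enumerate}
\end{fact}

We say that a $\bbP$-name in $W$ is \emph{over $M$} if it is definable in $V[G]$ with parameters from $M$.
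Below, $\Vdash$ refers to forcing with $\bbP$ over $W$ unless another poset is indicated.

\begin{lemma}\label{balance}
Let $N$ be a small model, and $D\in N$ a non-principal ultrafilter over $\om$ in $N$.
Let $\varphi$ be a sentence of the forcing language whose names are over $N$.
Then either every set diagonalizing $D$ forces $\varphi$, or every such set forces $\neg\varphi$.
\end{lemma}
\begin{proof}
Otherwise there are $a_0,a_1$ diagonalizing $D$ with $a_0\Vdash\varphi$ and $a_1\Vdash\neg\varphi$.
By Fact \ref{solovay}, for $l<2$ there are a poset $\bbQ_l\in N$ of size $<\ka$ and a $\bbQ_l$-name $\dot a_l\in N$
with the following property: for every $(N,\bbQ_l)$-generic $H\in V[G]$, the set
$\dot a_l^H$ diagonalizes $D$ and decides $\varphi$ as $a_l$ does.

For $q\in\bbQ_l$, consider the set of all $n$ such that some extension of $q$ forces $n\in\dot a_l$.
It lies in $N$ and its complement cannot be in $D$, so it is in $D$.
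Take an $N$-generic $H_0\times H_1\in V[G]$ for $\bbQ_0\times\bbQ_1$. By density,
$\dot a_0^{H_0}\cap\dot a_1^{H_1}$ is infinite. This set forces both $\varphi$ and $\neg\varphi$, a contradiction.
\end{proof}

Call a small model $M$ \emph{suitable} if it satisfies $\mathsf{CH}$ and $U\cap M\in M$.

\begin{lemma}\label{suitable}
\begin{enumerate}
\item Every real lies in a suitable model. Hence every name in $W$ is over some suitable model.
\item Let $M$ be suitable, $A\in M$ with $A\subseteq W$, and $\dot X$ a name over $M$. Then $\dot X^U\cap A\in M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Given a real and a condition $b$, take a small model $M$ of $\mathsf{CH}$ containing both.
In $M$ take a non-principal ultrafilter $D$ with $b\in D$. Since $D$ is countable, some $a\subseteq b$
diagonalizes it. If $a\in U$ then $U\cap M=D$. So (1) follows by density.

(2) Some element of $U$ diagonalizes $U\cap M$. By Lemma \ref{balance}, $y\in A$ belongs to $\dot X^U$ if and only if
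every set diagonalizing $U\cap M$ forces $\check y\in\dot X$. Now apply Fact \ref{solovay}(2).
\end{proof}

\section{Triple correlations}\label{sec3}
Let $\Gamma=A_5$, with identity $e$. We use only that $\Gamma$ is a non-trivial finite group
whose non-trivial irreducible complex representations have dimension at least $2$.

For a set $K$, the group $\Gamma^K$ carries the Haar probability measure, that is, the product of the uniform measures.
For a finite $F\subseteq K$, let $\E_F$ be the conditional expectation with respect to the coordinates in $F$.
For $w\in\Gamma^K$, let $\la_w$ be the distribution of the triple
\[
\seq{x_1,x_2,x_3}=\seq{x_1,\ x_2,\ x_2^{-1}x_1^{-1}w},
\]
where $x_1$ and $x_2$ are independent and Haar distributed. Then $x_1x_2x_3=w$, and each $x_l$ is Haar distributed.
The measure $\la_w$ is a product over the coordinates $i\in K$, whose $i$-th factor depends only on $w(i)$.
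We write $f\otimes g\otimes h$ for the function $f(x_1)g(x_2)h(x_3)$, and put
\[
\Lambda_w(f,g,h)=\int f\otimes g\otimes h\,d\la_w.
\]

\begin{lemma}\label{junta}
Let $f:\Gamma^K\to[0,1]$ be measurable and $\ep>0$. There is a set $J(f,\ep)\subseteq K$ of size at most $\ep^{-2}$
such that
\[
|\Lambda_w(f,g,h)-\Lambda_w(\E_Ff,\E_Fg,\E_Fh)|\le\ep
\]
for every finite $F\supseteq J(f,\ep)$, every $w\in\Gamma^K$, and all measurable $g,h:\Gamma^K\to[0,1]$.
\end{lemma}
\begin{proof}
An irreducible unitary representation $\rho$ of $\Gamma^K$ is a tensor product of non-trivial irreducible
representations of $\Gamma$ over a finite set of coordinates, its \emph{support}. So its dimension $d_\rho$ is at least
the size of its support. Put $\hat f(\rho)=\int f(x)\rho(x)\,dx$, and let $\|\cdot\|$ be the Hilbert--Schmidt norm.
Parseval's identity gives $\sum_\rho d_\rho\|\hat f(\rho)\|^2\le1$, and likewise for $g$ and $h$.

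Let $J(f,\ep)$ be the union of the supports of those $\rho$ with $\|\hat f(\rho)\|>\ep$.
Their dimensions add up to at most $\ep^{-2}$, so $|J(f,\ep)|\le\ep^{-2}$.

The number $\Lambda_w(f,g,h)$ is the value at $w$ of the convolution $f*g*h$. Hence
\[
\Lambda_w(f,g,h)=\sum_\rho d_\rho\,\mathrm{tr}\bigl(\hat f(\rho)\hat g(\rho)\hat h(\rho)\rho(w)^{-1}\bigr).
\]
This holds for every $w$, since both sides are continuous in $w$ and the series converges absolutely and uniformly.
Applying $\E_F$ to the three functions keeps exactly the terms whose support is contained in $F$.
In every other term $\|\hat f(\rho)\|\le\ep$. By the Cauchy--Schwarz inequality those terms contribute at most
$\ep\sum_\rho d_\rho\|\hat g(\rho)\|\,\|\hat h(\rho)\|\le\ep$.
\end{proof}

The bound on the size of $J(f,\ep)$ does not depend on $K$. This fails for abelian groups, where a
character of dimension $1$ can have arbitrarily large support.

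\medskip
For the rest of this section and in Section \ref{sec4}, fix a suitable model $M$ and a non-zero ordinal
$S\le\om_1^M$. Put $U_0=U\cap M$, and let $T$ be the set of terms over $S$ which lie in $M$.
By $\mathsf{CH}$, $T$ has size $\om_1$ in $M$.

An \emph{index set} is a set $K\in M$ of size at most $\om_1$ in $M$, together with a map $\tau:K\to T$ in $M$.
We call $\tau(i)$ the \emph{type} of $i$. Every $\gamma:S\to\Gamma$, whether or not it is in $M$, defines a point
$\bar\gamma\in\Gamma^K$ by
\[
\bar\gamma(i)=\lim\nolimits_{U_{\tau(i)}}\gamma.
\]
Our basic index set is the disjoint union
\[
I=S\sqcup(T\times\om_1^M),\qquad \tau(s)=s,\quad\tau(t,\xi)=t.
\]
Thus $\bar\gamma\restriction S=\gamma$. When an index set contains $I$, we require that it gives the same types to the
elements of $I$, and we regard functions on $\Gamma^I$ as functions on the larger power.

Index sets are countable in $V[G]$. A measurable function on $\Gamma^K$ in $M$ has a Borel representative which
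depends on countably many coordinates in the sense of $M$. We reinterpret it in $V[G]$ by its code.
Integrals, Fourier coefficients, and almost everywhere relations between such functions are absolute.

\begin{define}
Let $\seq{K_k\mid k<\om}\in M$ be a sequence of index sets containing $I$. Work in $M$.
Let $K=\prod_kK_k/U_0$, and identify $I$ with its diagonal image.
For $i\in K$ fix a representative $\seq{i_k\mid k<\om}$, constant if $i\in I$.
For $i\notin I$ put $\tau(i)=\seq{\tau(i_k)\mid k<\om}$. Then $K$ is an index set containing $I$.

Let $f_k\in L^\infty(\Gamma^{K_k})$ be uniformly bounded. If $F\subseteq K$ is finite, then for $U_0$-almost all $k$ the map
$i\mapsto i_k$ is a bijection from $F$ onto a set $F_k$. So $\E_{F_k}f_k$ can be read as a function on the finite set $\Gamma^F$.
Let $f_F$ be the pointwise limit of these functions along $U_0$.
The $f_F$ form a bounded martingale, so there is a unique $f\in L^\infty(\Gamma^K)$ with $\E_Ff=f_F$ for all $F$.
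We denote it by $\Lim f_k$.
\end{define}

For every $\gamma:S\to\Gamma$ and $i\in K$, the choice of types gives
\begin{equation}\label{types}
\bar\gamma(i)=\bar\gamma(i_k)\quad\text{for $U$-almost all $k$.}
\end{equation}
We will use the following properties of $\Lim$.
\begin{enumerate}
\item[(L1)] $\Lim$ is linear, preserves inequalities and constants, and
$\|\Lim f_k\|_1\le\lim_{U_0}\|f_k\|_1$.
\item[(L2)] If $u\in M$ depends on finitely many coordinates of $I$, then $\Lim(uf_k)=u\Lim f_k$.
\item[(L3)] If $g\in L^\infty(\Gamma^I)^M$ and $\|f_k-g\|_1\to0$, then $\Lim f_k=g$.
\end{enumerate}
The first two are checked on each $\E_F$. The third follows from them by approximating $g$ in $L^1$ by functions of
finitely many coordinates.

\begin{lemma}\label{limit}
Let $\seq{f_k}$, $\seq{g_k}$, $\seq{h_k}$ be sequences in $M$ of measurable functions $\Gamma^{K_k}\to[0,1]$, and let
$f$, $g$, $h$ be their limits under $\Lim$. Then for every $\gamma:S\to\Gamma$ and every Borel set $B\subseteq(\Gamma^I)^3$,
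\[
\int 1_B\cdot(f\otimes g\otimes h)\,d\la_{\bar\gamma}
=\lim_{k\to U}\int 1_B\cdot(f_k\otimes g_k\otimes h_k)\,d\la_{\bar\gamma}.
\]
Neither $\gamma$ nor $B$ is assumed to be in $M$.
\end{lemma}
\begin{proof}
First let $B$ be the whole space, and fix a rational $\ep>0$. The sequence of the sets $J(f_k,\ep)$ is in $M$, and their sizes
are bounded. Hence there is a finite $F\subseteq K$ such that $J(f,\ep)\subseteq F$, and $J(f_k,\ep)\subseteq F_k$ for
$U_0$-almost all $k$. By (\ref{types}) and the definition of $\Lim$,
\[
\Lambda_{\bar\gamma}(\E_Ff,\E_Fg,\E_Fh)=
\lim_{k\to U}\Lambda_{\bar\gamma}(\E_{F_k}f_k,\E_{F_k}g_k,\E_{F_k}h_k),
\]
because both sides are sums over the finite set $(\Gamma^F)^3$.
By Lemma \ref{junta}, the two sides of the required equation differ by at most $2\ep$. So they are equal.

By (L2), the equation now holds when $B$ is a product of three basic clopen sets. Hence it holds for all clopen $B$.
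The measure $\la_{\bar\gamma}$ has the same marginal on $(\Gamma^I)^3$ for $K$ and for every $K_k$, and all integrands lie in $[0,1]$.
So the general case follows by approximating $B$ in this marginal by clopen sets.
\end{proof}

\section{Ultrafilters in random extensions}\label{sec4}
In $M$, let $\bbB$ be the measure algebra of $\Gamma^I$, and let $\calA=\bbB^\om$ with the coordinatewise Boolean operations.
By $\mathsf{CH}$, $\calA$ has size $\om_1$ in $M$. For $Y=\seq{Y_n\mid n<\om}\in\calA$ and $x\in\Gamma^I$, put
\[
Y[x]=\{n\mid x\in Y_n\}.
\]
Almost every $x$ is random over $M$. For such $x$, the map $Y\mapsto Y[x]$ is a homomorphism from $\calA$ onto $\p(\om)^{M[x]}$.
The aim of this section is the following.

\begin{prop}\label{oracle}
There is a Boolean homomorphism $r:\calA\to\bbB$ in $M$ with the following property.
Let $\gamma:S\to\Gamma$, $a\in U$, and $Y^1,Y^2,Y^3\in\calA$. Then for $\la_{\bar\gamma}$-almost every $\seq{x_1,x_2,x_3}$,
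if $x_l\in r(Y^l)$ for $l=1,2,3$, then
\[
a\cap Y^1[x_1]\cap Y^2[x_2]\cap Y^3[x_3]\neq\emptyset.
\]
\end{prop}

We approximate $r$ by maps which may take fractional values and may use extra coordinates.

\begin{define}
A \emph{sampler} is a map $m:\calA\to L^\infty(\Gamma^K)$ in $M$, where $K\supseteq I$ is an index set, such that
$m$ is finitely additive, $m(Y)\ge0$ for all $Y$, and $m(1)=1$.

A \emph{test} is a tuple $\theta=\seq{\gamma,a,Y^1,Y^2,Y^3}$ as in Proposition \ref{oracle}.
Let $B_\theta\subseteq(\Gamma^I)^3$ be the set of triples with $a\cap Y^1[x_1]\cap Y^2[x_2]\cap Y^3[x_3]=\emptyset$, and put
\[
\Delta_\theta(m)=\int 1_{B_\theta}\cdot\bigl(m(Y^1)\otimes m(Y^2)\otimes m(Y^3)\bigr)\,d\la_{\bar\gamma}.
\]
The sampler $m$ is \emph{valid} if $\Delta_\theta(m)=0$ for every test $\theta$.
It \emph{settles} $Y$ if $m(Y)=1_A$ for some $A\in\bbB$.
\end{define}

Validity is a property in $V[G][U]$. All the constructions below take place in $M$ and do not refer to it.

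If $\seq{m_k\mid k<\om}\in M$ is a sequence of samplers, then $Y\mapsto\Lim m_k(Y)$ is a sampler by (L1).
We denote it by $\Lim m_k$. By Lemma \ref{limit},
\begin{equation}\label{delta}
\Delta_\theta(\Lim m_k)=\lim_{k\to U}\Delta_\theta(m_k).
\end{equation}
In particular a limit of valid samplers is valid.

\begin{lemma}\label{start}
There is a valid sampler.
\end{lemma}
\begin{proof}
Define $m_k:\calA\to L^\infty(\Gamma^I)$ by $m_k(Y)=1_{Y_k}$. Let $\theta=\seq{\gamma,a,Y^1,Y^2,Y^3}$ be a test.
If $k\in a$, then the integrand of $\Delta_\theta(m_k)$ vanishes, since $k$ would lie in an empty intersection.
As $a\in U$, equation (\ref{delta}) shows that $\Lim m_k$ is valid.
\end{proof}

\begin{lemma}\label{step}
There is an operation in $M$ which assigns to a sampler $m$ and $Y\in\calA$ a sampler $m^+$ such that:
\begin{enumerate}
\item $m^+$ settles $Y$.
\item If $m$ settles $Z$, then $m^+(Z)=m(Z)$.
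\item If $m$ is valid, then so is $m^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K$ be the index set of $m$. First we make the value at $Y$ an indicator function.
Let $A=\{x\in\Gamma^K\mid m(Y)(x)\ge1/2\}$, and define
\[
m'(Z)=\begin{cases}
m(Z\wedge Y)/m(Y)&\text{on $A$},\\
m(Z\wedge\neg Y)/m(\neg Y)&\text{outside $A$}.
\end{cases}
\]
Then $m'$ is a sampler, $m'(Y)=1_A$, and $m'(Z)\le2m(Z)$ for every $Z$.
By the last inequality, $m'$ is valid if $m$ is. Applying the inequality to $Z$ and to $\neg Z$, we also see that
$m'(Z)=m(Z)$ whenever $m$ settles $Z$.

Next we move $A$ into the coordinates of $I$. In $M$, take a countable $C\subseteq K$ such that $A$ depends only on the coordinates in $C$.
Enlarging $C$ if necessary, we may list $C\setminus I$ without repetition as $\seq{j_n\mid n<N}$, where $N\le\om$.
Every type occurs uncountably often in $I$. So we can choose distinct $i_n\in I\setminus C$ with $\tau(i_n)=\tau(j_n)$.
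For $k<\om$ let
\[
K_k=K\setminus\{j_n\mid n<\min(k,N)\}.
\]
Let $\sigma_k:\Gamma^{K_k}\to\Gamma^K$ extend a point $x$ by putting $x(j_n)=x(i_n)$ for $n<\min(k,N)$.
The image of the Haar measure under $\sigma_k$ is the Haar measure conditioned on an event of positive probability.
Hence
\[
m_k(Z)=m'(Z)\circ\sigma_k
\]
is well defined in $L^\infty(\Gamma^{K_k})$, and $m_k$ is a sampler. If $m$ settles $Z$, then $m_k(Z)=m(Z)$, because $\sigma_k$ does not
change the coordinates in $I$.

\begin{claim}
If $m'$ is valid, then so is $m_k$.
\end{claim}
\begin{proof}
Fix a test $\theta$ with first component $\gamma$. Since $i_n$ and $j_n$ have the same type, $\bar\gamma(i_n)=\bar\gamma(j_n)$.
So $\la_{\bar\gamma}$ has the same factor at these two coordinates. This factor is the uniform measure on a set of $|\Gamma|^2$ triples.
Consider the event that
\[
x_l(j_n)=x_l(i_n)\quad\text{for $l=1,2,3$ and $n<\min(k,N)$.}
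\]
It has probability at least $|\Gamma|^{-2k}$. The image of $\la_{\bar\gamma}$ under $\sigma_k\times\sigma_k\times\sigma_k$ is
$\la_{\bar\gamma}$ conditioned on this event. The set $B_\theta$ depends only on coordinates in $I$.
Therefore $\Delta_\theta(m_k)\le|\Gamma|^{2k}\Delta_\theta(m')=0$.
\end{proof}

Let $A'\in\bbB$ be obtained from $A$ by renaming every coordinate $j_n$ as $i_n$.

\begin{claim}
$\|m_k(Y)-1_{A'}\|_1\to0$.
\end{claim}
\begin{proof}
Given $\ep>0$, take a set $A_0$ which depends on finitely many coordinates in $C$ and differs from $A$ by a set of measure $<\ep$.
Let $A_0'$ be its renaming. Both $\sigma_k$ and the full renaming read the coordinates in $C$ from pairwise distinct coordinates.
So both preserve the measure of sets which depend only on $C$. For large $k$ we have $1_{A_0}\circ\sigma_k=1_{A_0'}$.
For such $k$, $\|1_A\circ\sigma_k-1_{A'}\|_1<2\ep$.
\end{proof}

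Put $m^+=\Lim m_k$. By (L3), $m^+(Y)=1_{A'}$ and (2) holds. Clause (3) follows from (\ref{delta}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{oracle}]
Work in $M$. Enumerate $\calA$ as $\seq{Z_\alpha\mid\alpha<\om_1}$, and define samplers $m_\alpha$ for $\alpha<\om_1$.
Let $m_0$ be the sampler of Lemma \ref{start}. Obtain $m_{\alpha+1}$ from $m_\alpha$ and $Z_\alpha$ by Lemma \ref{step}.
For limit $\alpha$, choose an increasing sequence $\seq{\alpha_k\mid k<\om}$ cofinal in $\alpha$, and let $m_\alpha=\Lim m_{\alpha_k}$.
By induction, using (L3) at limits, $m_\alpha(Z_\beta)=m_{\beta+1}(Z_\beta)$ whenever $\beta<\alpha$.
Define $r(Z_\beta)\in\bbB$ by $m_{\beta+1}(Z_\beta)=1_{r(Z_\beta)}$.

In $V[G][U]$, induction on $\alpha$ shows that every $m_\alpha$ is valid.
For any finitely many $Y\in\calA$, a single valid sampler takes the values $1_{r(Y)}$ at all of them.
Its additivity shows that $r$ is a Boolean homomorphism, and its validity gives the required property.
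\end{proof}

\section{Ultrafilters over countable sets}\label{sec5}
We now identify the ultrafilters defined over a suitable model. The case $S=\om_1^M$ of the next proposition
will be used in Section \ref{sec6}.

\begin{prop}\label{key}
Let $M$ be suitable and $0<S\le\om_1^M$. Let $D\in W[U]$ be an ultrafilter over $S$ which has a name over $M$.
Then $D=U_t$ for some term $t\in M$.
\end{prop}
\begin{proof}
We may assume that the name $\dot D$ is forced by every condition to be an ultrafilter over $S$.
Take $I$, $\calA$, and $r$ from Sections \ref{sec3} and \ref{sec4}. For $x\in\Gamma^I$ random over $M$, put
\[
U^x=\{Y[x]\mid Y\in\calA,\ x\in r(Y)\}\in M[x].
\]
The set $\{Y\mid x\in r(Y)\}$ is an ultrafilter on $\calA$.
Apply Proposition \ref{oracle} with $Y^2=Y^3=1$ and cofinite $a$, and recall that $\calA$ is countable in $V[G]$.
We see that, for almost every $x$, this ultrafilter contains no $Y$ with $Y[x]$ finite.
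Hence for almost every $x$, $U^x$ is a non-principal ultrafilter over $\om$ in the small model $M[x]$.

For such $x$, Lemma \ref{balance} gives a unique $\Phi(x)\in\Gamma$ such that every set diagonalizing $U^x$ forces
\[
\lim\nolimits_{\dot D}(x\restriction S)=\Phi(x).
\]
The function $\Phi$ is definable in $V[G]$ with parameters from $M$, and $I$ is countable.
By Fact \ref{solovay}, $\Phi$ is measurable.

\begin{claim}\label{product}
For every $\gamma:S\to\Gamma$ and $\la_{\bar\gamma}$-almost every $\seq{x_1,x_2,x_3}$,
\[
\lim\nolimits_D\gamma=\Phi(x_1)\Phi(x_2)\Phi(x_3).
\]
\end{claim}
\begin{proof}
Let $g=\lim_D\gamma$, and take $a\in U$ which forces $\lim_{\dot D}\gamma=g$.
For almost every triple, the three ultrafilters $U^{x_l}$ are defined and non-principal. By Proposition \ref{oracle},
we may also assume that $\{a\}\cup U^{x_1}\cup U^{x_2}\cup U^{x_3}$ has the finite intersection property.
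This family is countable and contains the cofinite sets. So some infinite $b\subseteq a$ diagonalizes it.

The condition $b$ forces $\lim_{\dot D}\gamma=g$, and it forces $\lim_{\dot D}(x_l\restriction S)=\Phi(x_l)$ for $l=1,2,3$.
On $S$ we have $x_1x_2x_3=\gamma$. Limits along an ultrafilter respect products in a finite group, so the claim follows.
\end{proof}

Choose a finite $F\subseteq I$ and a function $\Psi:\Gamma^I\to\Gamma$ which depends only on the coordinates in $F$,
such that $\Psi$ differs from $\Phi$ on a set of measure $<1/6$.
By Claim \ref{product}, the product $\Psi(x_1)\Psi(x_2)\Psi(x_3)$ takes the value $\lim_D\gamma$ with $\la_{\bar\gamma}$-probability $>1/2$.
The distribution of this product depends only on $\bar\gamma\restriction F$.
Therefore $\lim_D\gamma$ depends only on $\bar\gamma\restriction F$.

Suppose that $D\neq U_{\tau(i)}$ for all $i\in F$. Then there is $X\in D$ which lies in none of these finitely many ultrafilters.
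Fix $g\neq e$ in $\Gamma$, and let $\gamma$ take the value $g$ on $X$ and $e$ elsewhere.
Then $\bar\gamma\restriction F$ is constantly $e$, just as for the constant function with value $e$.
But the $D$-limits of the two functions are $g$ and $e$. This is a contradiction.
So $D=U_{\tau(i)}$ for some $i\in F$.
\end{proof}

The remaining arguments of this section are standard. They use only $\DC$ and the selectivity of $U$, so they work in $W[U]$.

\begin{lemma}\label{sums}
\begin{enumerate}
\item For every term $t$ over $\om$, $U_t$ is isomorphic to an iterated sum of $U$.
\item Any two iterated sums of $U$ are comparable in the Rudin--Keisler order.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We use induction on $t$. The case $t\in\om$ is trivial, so let $t=\seq{t_n\mid n<\om}$.
If $U_t=U_{t_n}$ for some $n$, we are done. Otherwise choose $A_n\in U_{t_n}\setminus U_t$ for each $n$.
Then $\{m\mid A_n\notin U_{t_m}\}\in U$. By selectivity there is $H\in U$ such that $A_n\notin U_{t_m}$ whenever $n<m$ are in $H$.
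For $m\in H$ put $B_m=A_m\setminus\bigcup_{n\in H\cap m}A_n$. These sets are pairwise disjoint, and $B_m\in U_{t_m}$.
Hence $U_t$ is isomorphic to $\sum_UU_{t_m}$. Now apply the induction hypothesis and the Countable Choice.

(2) We use induction on the first sum. A principal ultrafilter is below every ultrafilter, so consider $\sum_UD_n$ and $\sum_UD_n'$.
By the induction hypothesis and symmetry, we may assume that $D_n$ is below $D_n'$ for $U$-almost all $n$.
Choosing witnessing maps for these $n$ and combining them, we see that $\sum_UD_n$ is below $\sum_UD'_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Let $D\in W[U]$ be an ultrafilter over $\om$. By Lemma \ref{suitable}(1) and Proposition \ref{key}, $D=U_t$ for a term $t$ over $\om$.
Lemma \ref{sums} now gives Theorem \ref{main} and the linearity of the Rudin--Keisler order.

Every sum $\sum_UD_n$ projects onto $U$, which completes (1).
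If almost all $D_n$ are principal, the sum is isomorphic to $U$. If not, the projection is neither constant nor finite-to-one on any
measure one set, so the sum is not a P-point. This gives (2).

Terms over $\om$ are coded by reals, so $t\mapsto U_t$ yields a surjection from $\R$ onto $\beta\om$ in $W[U]$.
An injection from $\p(\R)$ into $\beta\om$ would then give a surjection from $\R$ onto $\p(\R)$, contrary to Cantor's theorem.
This gives (3).
\end{proof}

For Theorem \ref{zfc} we need two known results.

\begin{fact}[In $\ZFC$]\label{lc}
Let $\ka$ be a supercompact cardinal.
\begin{enumerate}
\item \textup{(Shelah--Woodin \cite{SW})} $L(\R)$ is elementarily equivalent to $L(\R)$ of any $\Col(\om,{<}\ka)$-extension.
\item \textup{(Todorcevic, see \cite{F1})} Every selective ultrafilter over $\om$ is generic over $L(\R)$ for $\seq{[\om]^\om,\subseteq^*}$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem \ref{zfc}]
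By Theorem \ref{main}, the Solovay model satisfies the sentence ``$\bbP$ forces that every ultrafilter over $\om$ is
isomorphic to an iterated sum of the generic ultrafilter''. By Fact \ref{lc}(1), the true $L(\R)$ satisfies it too.
By Fact \ref{lc}(2), it applies to $U$. Conversely, an ultrafilter over $\om$ which is isomorphic to an iterated sum of $U$ is
definable from $U$ and a real, and so it belongs to $L(\R)[U]$.
\end{proof}

\section{Larger index sets and \L o\'s's theorem}\label{sec6}
We show that ultrafilters over reals, over ordinals, and over sets of ordinals have countable measure one sets.
The first lemma says that each $U_t$ is countable closed in the sense of Baumgartner \cite{Ba}.

\begin{lemma}\label{closed}
Let $t$ be a term over $\om$, and $f$ a map from $\om$ into a compact metric space.
Then there is $A\in U_t$ such that $f``A$ has countable closure.
\end{lemma}
\begin{proof}
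We use induction on $t$. Let $t=\seq{t_n\mid n<\om}$, and put $y_n=\lim_{U_{t_n}}f$ and $y=\lim_Uy_n$.
Choose $A_n\in U_{t_n}$ such that $f``A_n$ has countable closure and lies within distance $2^{-n}$ of $y_n$.
Take $H\in U$ such that $\seq{y_n\mid n\in H}$ converges to $y$. Then $A=\bigcup_{n\in H}A_n$ is in $U_t$.
A point of the closure of $f``A$ is either $y$ or a point of the closure of some $f``A_n$.
\end{proof}

\begin{prop}\label{reals}
In $W[U]$, every ultrafilter $D$ over ${}^\om2$ has a countable measure one set.
\end{prop}
\begin{proof}
Define an ultrafilter $D'\in W[U]$ over the countable set ${}^{<\om}2$ by
\[
A\in D'\iff\bigl\{y\in{}^\om2\bigm|\{n\mid y\restriction n\in A\}\in U\bigr\}\in D.
\]
We regard ${}^{\le\om}2$ as a compact metric space in which $y\restriction n$ converges to $y$.
By Proposition \ref{key} and Lemma \ref{closed}, some $A\in D'$ has countable closure in this space.
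For $D$-almost all $y$, infinitely many initial segments of $y$ are in $A$. Every such $y$ lies in the closure of $A$.
\end{proof}

For ordinals we use the following theorem, which plays a similar role in \cite{U}.

\begin{fact}[Donder \cite{D}, in $\ZFC$]\label{donder}
Suppose there is no inner model with a measurable cardinal. Let $D$ be a uniform ultrafilter over a cardinal $\mu>\om_1$.
Then there are $X_\xi\in D$ for $\xi<\om_1$ such that every point lies in only finitely many $X_\xi$.
\end{fact}

{\bf From here to the end of the proof of Theorem \ref{large}, we assume $V=L$.}
Then every small model is contained in $W$, and it has no inner model with a measurable cardinal.

\begin{prop}\label{ordinals}
In $W[U]$, every ultrafilter $D$ over an ordinal $\la$ has a countable measure one set.
\end{prop}
\begin{proof}
Take a suitable $M$ such that $D$ has a name over $M$. By Lemma \ref{suitable}(2), $D\cap M\in M$, and it is an ultrafilter
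over $\la$ in $M$. Let $\mu$ be the least cardinality in $M$ of one of its elements.
If $\mu<\ka$, that element is countable in $W$.

Suppose $\mu\ge\ka$, and put $S=\om_1^M$. By Fact \ref{donder} there is a sequence $\seq{X_\xi\mid\xi<S}\in M$ of elements of $D$
such that every $\eta<\la$ lies in only finitely many of them. Define $f:\la\to S$ in $M$ by
$f(\eta)=\sup\{\xi\mid\eta\in X_\xi\}$. Then $f_*(D)$ has a name over $M$, and it contains every final segment of $S$.
By Proposition \ref{key}, $f_*(D)=U_t$ for a term $t\in M$. So it contains a set which is countable in $M$, and hence bounded in $S$.
This is a contradiction.
\end{proof}

\begin{fact}[Spector \cite{Sp}, Usuba \cite{U}, in $\ZF$]\label{los}
Let $D$ be an ultrafilter over a set $J$. \L o\'s's theorem holds for all ultraproducts by $D$ with non-empty product
if and only if every family $\{A_j\mid j\in J\}$ of non-empty sets has a choice function on a measure one set.
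\end{fact}

\begin{proof}[Proof of Theorem \ref{large}]
We may assume that $D$ is an ultrafilter over $\p(\la)$ in $W[U]$, for some ordinal $\la$.
By Lemma \ref{suitable}, every $X\subseteq\la$ in $W[U]$ lies in a small model.
So there are a poset $\bbQ\in L_\ka$ and a $\bbQ$-name $\dot X\in L$ such that $X=\dot X^H$ for some $(L,\bbQ)$-generic $H\in W$.
Let $\iota(X)$ be the least such pair $\seq{\bbQ,\dot X}$ in the canonical well-ordering of $L$.
The map $\iota$ is in $W[U]$, and its range is well-orderable.
By Proposition \ref{ordinals} there is a countable set $C$ of such pairs with $\iota^{-1}(C)\in D$.

For $\seq{\bbQ,\dot X}\in C$, the Boolean completion of $\bbQ$ in $L$ is countable in $W$.
For each value taken by the truth value of ``$\xi\in\dot X$'', pick the least $\xi<\la$ which takes it.
Let $B$ be the set of all ordinals picked for all pairs in $C$. It is countable, and the map
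\[
X\mapsto\seq{\iota(X),X\cap B}
\]
is injective on $\iota^{-1}(C)$. Hence this measure one set injects into ${}^\om2$.
By Proposition \ref{reals}, $D$ has a countable measure one set.

By Theorem \ref{main}, $D$ is isomorphic to an iterated sum of $U$.
Since the Countable Choice holds, Fact \ref{los} gives \L o\'s's theorem for $D$.
\end{proof}

If $D'=f_*(D)$ and both ultrafilters satisfy \L o\'s's theorem, then $[g]\mapsto[g\circ f]$ is an elementary embedding of the
ultrapower by $D'$ into the ultrapower by $D$. Combining our results, we have:

\begin{cor}
If $\ZFC+$``there is an inaccessible cardinal'' is consistent, then so is $\ZF+\DC+\WUF$ together with the following statements:
\begin{enumerate}
\item $\beta\om$ is a surjective image of $\R$.
\item \L o\'s's theorem holds for every ultrafilter over a set of sets of ordinals.
\item These ultrafilters are linearly ordered by the Rudin--Keisler order. Hence the ultrapowers of any structure by them are
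pairwise comparable under elementary embeddability.
\end{enumerate}
\end{cor}

\begin{note}
Theorem \ref{large}, unlike Theorem \ref{main}, needs some assumption on the ground model.
If $W$ satisfies the Axiom of Determinacy, then $\om_1$ is measurable in $W$. It remains measurable in $W[U]$, since no
sets of ordinals are added.
\end{note}

Our arguments do not cover arbitrary quotients of the reals, such as the set of all countable sets of reals.
So we do not know the answer to the following.

\begin{question}\label{open}
Suppose the Solovay model is built over $L$. Does every ultrafilter in $L(\R)[U]$ have a countable measure one set?
Does $\LT$ hold in $L(\R)[U]$?
\end{question}

\begin{question}
Is an inaccessible cardinal needed for the consistency of $\ZF+\DC+\WUF+$``the Rudin--Keisler order on $\beta\om$ is linear''?
\end{question}

\begin{thebibliography}{99}
\bibitem{Ba} J.~E.~Baumgartner, \emph{Ultrafilters on $\om$}, J. Symbolic Logic 60 (1995), 624--639.
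\bibitem{BK} A.~Bhangale and S.~Khot, \emph{Optimal inapproximability of satisfiable $k$-LIN over non-abelian groups}, Proc. 53rd ACM STOC, 2021.
\bibitem{B1} A.~Blass, \emph{A model without ultrafilters}, Bull. Acad. Polon. Sci. 25 (1977), 329--331.
\bibitem{B2} A.~Blass, \emph{Selective ultrafilters and homogeneity}, Ann. Pure Appl. Logic 38 (1988), 215--255.
\bibitem{DT} C.~A.~Di Prisco and S.~Todorcevic, \emph{Perfect-set properties in $L(\R)[U]$}, Adv. Math. 139 (1998), 240--259.
\bibitem{D} H.-D.~Donder, \emph{Regularity of ultrafilters and the core model}, Israel J. Math. 63 (1988), 289--322.
\bibitem{DGK} H.~Duncan, G.~Goldberg and A.~Karagila, \emph{Large cardinals, small violations of choice}, arXiv:2611.05140.
\bibitem{EHR} L.~Engebretsen, J.~Holmerin and A.~Russell, \emph{Inapproximability results for equations over finite groups}, Theoret. Comput. Sci. 312 (2004), 17--45.
\bibitem{F1} I.~Farah, \emph{Semiselective coideals}, Mathematika 45 (1998), 79--103.
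\bibitem{F2} I.~Farah, \emph{Analytic quotients}, Mem. Amer. Math. Soc. 148 (2000), no.~702.
\bibitem{G} W.~T.~Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. 17 (2008), 363--387.
\bibitem{HMW} J.~M.~Henle, A.~R.~D.~Mathias and W.~H.~Woodin, \emph{A barren extension}, Lecture Notes in Math. 1130, Springer, 1985, 195--207.
\bibitem{H} P.~E.~Howard, \emph{\L o\'s' theorem and the Boolean prime ideal theorem imply the axiom of choice}, Proc. Amer. Math. Soc. 49 (1975), 426--428.
\bibitem{K1} K.~Kunen, \emph{Some applications of iterated ultrapowers in set theory}, Ann. Math. Logic 1 (1970), 179--227.
\bibitem{K2} K.~Kunen, \emph{Ultrafilters and independent sets}, Trans. Amer. Math. Soc. 172 (1972), 299--306.
\bibitem{LZ} P.~B.~Larson and J.~Zapletal, \emph{Geometric Set Theory}, Math. Surveys Monogr. 248, Amer. Math. Soc., 2020.
\bibitem{P} B.~Posp\'i\v{s}il, \emph{Remark on bicompact spaces}, Ann. of Math. 38 (1937), 845--846.
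\bibitem{RT} D.~Raghavan and S.~Todorcevic, \emph{Cofinal types of ultrafilters}, Ann. Pure Appl. Logic 163 (2012), 185--199.
\bibitem{SW} S.~Shelah and W.~H.~Woodin, \emph{Large cardinals imply that every reasonably definable set of reals is Lebesgue measurable}, Israel J. Math. 70 (1990), 381--394.
\bibitem{So} R.~M.~Solovay, \emph{A model of set-theory in which every set of reals is Lebesgue measurable}, Ann. of Math. 92 (1970), 1--56.
\bibitem{Sp} M.~Spector, \emph{Ultrapowers without the axiom of choice}, J. Symbolic Logic 53 (1988), 1208--1219.
\bibitem{U} T.~Usuba, \emph{A note on \L o\'s's theorem without the Axiom of Choice}, Bull. Polish Acad. Sci. Math. 72 (2024), 17--44.
\end{thebibliography}

\end{document}
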